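\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ent}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Mean Field Limits of Hard Rod Models and the Exactness of Onsager's Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

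\begin{abstract}
Onsager's theory of the isotropic--nematic transition describes a gas of long hard rods by a free energy that keeps only the second virial coefficient. The transition occurs at densities where the virial series is not under control. We prove that the truncation is exact in the limit of infinite aspect ratio, at every density on Onsager's scale. For rods of length $1$ and diameter $\eps$ in three dimensions, with continuous positions and orientations, the rescaled pressure differs from Onsager's by $O(\sqrt\eps)$, uniformly in the volume. The empirical measure satisfies a large deviation principle whose rate function is the Onsager functional. The limiting density has a jump, and beyond the jump the rods are orientationally ordered over $o(\eps^{-1/4})$ rod lengths. The proof represents the Gibbs ensemble as a measure-valued birth process and studies its large-population limit.
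\end{abstract}
\maketitle

\section{Introduction}

Suspensions of rod-shaped viruses and stiff polymers align spontaneously when they are concentrated enough. Onsager \cite{On} explained in 1949 that no attraction is needed for this. Aligned rods lose orientational entropy, but they exclude less volume from one another, and at high concentration the second effect wins. His theory is the basic model of lyotropic liquid crystals and of entropy-driven order \cite{VL}.

The theory rests on one approximation. For rods of length $1$ and diameter $\eps$, at number density of order $1/\eps$, all virial coefficients beyond the second are discarded. Onsager supported this with an estimate of the third coefficient, and later computations of the next few coefficients agree with him \cite{Fr}. However, the transition lies far outside the range in which the virial series is known to converge. Whether the truncation gives the true free energy there as $\eps\to0$ has, to our knowledge, remained open. In this work we prove that it does.

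To illustrate the result, let the rods have activity $\lambda/\eps$ in a periodic box of side $R$, and let $Z$ be the grand canonical partition function. Write $\sigma$ for the uniform probability measure on the sphere $\Sp$. Onsager's functional and pressure are
\begin{equation}\label{eq:onsager}
\Phi_\lambda(\psi)=\int\psi\Big(\log\frac\psi\lambda-1\Big)d\sigma+\iint|u\times u'|\,\psi(u)\psi(u')\,\sigma(du)\sigma(du'),
\qquad P(\lambda)=-\min_{\psi\ge0}\Phi_\lambda(\psi).
\end{equation}
Theorem \ref{thm:main} gives, for every $\lambda>0$,
\[
\big|\eps R^{-3}\log Z-P(\lambda)\big|\le C_\lambda\sqrt\eps\qquad\text{for all }R\ge4,\ \eps\le\tfrac12 .
\]
In particular the thermodynamic limit may be taken before $\eps\to0$. The theorem also allows external fields and hard walls. We go on to prove a large deviation principle, and to deduce the density jump and the appearance of orientational order in the particle system.

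Our approach comes from reaction kinetics. Isaacson, Ma and Spiliopoulos \cite{IMS}, building on ideas from population dynamics \cite{FM}, describe a reacting system with a varying number of particles as a measure-valued process driven by thinned Poisson measures. Its martingale part vanishes in the large-population limit, and its drift gives an integro-differential equation that is controlled by Gronwall's inequality. We apply this scheme to an equilibrium problem. Giving each rod an artificial birth time turns the Gibbs ensemble into the reaction $\varnothing\to\text{rod}$, with a random rate that vanishes wherever there is no room. The new step is a martingale estimate for the set of places where a rod still fits. It holds for \emph{every} bounded birth rate, so we never need to know the rate that produces the Gibbs ensemble. This is why no low-density assumption appears.

The closest rigorous results are of three kinds. First, cluster expansions justify density functionals for rods at low density \cite{JKT}, and uniqueness criteria for repulsive interactions reach activities of about $e$ divided by the mean excluded volume \cite{MP}. These results concern the isotropic phase, well below the transition. A critique of Onsager's derivation, with a mean field argument for a wider range of densities, is given in \cite{PVZ}. Second, nematic order has been proved for rods on a lattice \cite{IVZ,DG} and for plates in $\R^3$ \cite{DGJ}, in each case with finitely many orientations. Third, the functional \eqref{eq:onsager} has been studied as a variational problem \cite{KR,Vo}, without a derivation from particles. Our theorem is the analogue for hard rods of the Lebowitz--Penrose theorem on the van der Waals limit \cite{LP}. Their argument uses that the long-range forces are weak and vary slowly. A hard core has neither property.

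Several of our tools are borrowed. Writing a free energy as the value of a control problem is due to Bou\'e and Dupuis \cite{BD}, and for Poisson noise to \cite{BDM}. Revealing a Gibbs measure gradually in order to prove a mean field bound appears in \cite{El} and, for lower tails of subgraph counts, in \cite{KS}. Tracking the available positions by martingales is standard for random greedy algorithms \cite{BB}. The smoothing produced by averaging over orientations is a form of velocity averaging \cite{GLPS}.

We do not prove that the pressure is singular at a fixed $\eps>0$, or that the order has infinite range at a fixed $\eps>0$. As in \cite{LP}, the sharp transition is obtained in the limit. Those two questions are not settled here.

Section \ref{s:not} defines the model, Section \ref{s:proc} introduces birth processes, and Section \ref{s:ass} fixes the scaling. The results and examples are in Section \ref{s:main}. Section \ref{s:equiv} relates birth processes to the Gibbs ensemble, and Section \ref{s:proofs} contains the main estimates. The appendices treat the interaction operators and the minimizers of \eqref{eq:onsager}.

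\section{Notation and preliminary definitions}\label{s:not}

Throughout, $0<\eps\le1/2$ and $R\ge4$. Let $\T=\R^3/R\mathbb Z^3$ and $X=\T\times\Sp$, with reference measure $dz=dx\,\sigma(du)$.

\begin{definition}
The \emph{rod} $z=(x,u)\in X$ has axis $\{x+su:|s|\le1/2\}$. Two rods \emph{overlap}, written $z\sim z'$, if their axes are at distance less than $\eps$. Equivalently, $x-x'$ belongs to the $\eps$-neighborhood $E_{u,u'}$ of the parallelogram $\{su+s'u':|s|,|s'|\le1/2\}$.
\end{definition}

The set $E_{u,u'}$ lies in the ball of radius $3/2$, and by Steiner's formula its volume is
\begin{equation}\label{eq:steiner}
|E_{u,u'}|=2\eps|u\times u'|+2\pi\eps^2+\tfrac43\pi\eps^3 .
\end{equation}

\begin{definition}
For a bounded measurable $\lambda:X\to[0,\infty)$, the partition function and the rescaled pressure are
\[
Z=\sum_{N\ge0}\frac{\eps^{-N}}{N!}\int_{X^N}1\{z_i\not\sim z_j\text{ for }i\ne j\}\prod_{i=1}^N\lambda(z_i)\,dz_i,
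\qquad p_{\eps,R}(\lambda)=\eps R^{-3}\log Z .
\]
The \emph{Gibbs ensemble} is the random configuration $\eta=\sum_i\delta_{z_i}$ whose law is given by the summands divided by $Z$. Its empirical measure is $\mu=\eps\eta$.
\end{definition}

All pairings on $X$ are taken per unit volume:
\[
\la f,g\ra=R^{-3}\int_Xfg\,dz,\qquad\la f,\mu\ra=R^{-3}\int_Xf\,d\mu .
\]
We identify a density with the measure it defines. Writing $f(x,u)=\sum_kf_k(u)e^{ik\cdot x}$ with $k\in(2\pi/R)\mathbb Z^3$, set
\[
\|f\|_s^2=\sum_k(1+|k|^2)^s\int|f_k|^2d\sigma,\qquad s\in\{-1,0,1\},
\]
and let $H^s$ be the corresponding space. Thus $\|f\|_0^2=\la f,f\ra$ and $\|f\|_1^2=\|f\|_0^2+\|\nabla_xf\|_0^2$.

We metrize weak convergence of finite measures on $X$ by $d(\mu,\mu')=\sum_i2^{-i}|\la\theta_i,\mu-\mu'\ra|$. Here the $\theta_i$ are smooth, $|\theta_i|\le1$, $\theta_1=1$, and their span is dense in $C(X)$. A metric $d$ for finite measures on $\Sp$ is defined in the same way.

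\begin{definition}
The microscopic interaction operator is
\[
Wf(z)=\eps^{-1}\int_X1\{z\sim z'\}f(z')\,dz'.
\]
The limiting operator is $K=SK_0S$, where
\[
Sf(x,u)=\int_{-1/2}^{1/2}f(x+su,u)\,ds,\qquad K_0f(x,u)=2\int|u\times u'|f(x,u')\,\sigma(du').
\]
\end{definition}

These operators are symmetric and preserve nonnegativity. We have $K1=\pi/2$, and $W1$ is bounded by an absolute constant by \eqref{eq:steiner}.

\begin{definition}
For a density $f\ge0$ that vanishes where $\lambda$ does, the \emph{Onsager functional} is
\[
F(f)=\Ent(f)+\tfrac12\la f,Kf\ra,\qquad\Ent(f)=\Big\la f,\log\frac f\lambda-1\Big\ra .
\]
We put $F=+\infty$ on all other finite measures.
\end{definition}

The function $a\mapsto a(\log(a/\lambda)-1)$ increases for $a\ge\lambda$. Hence
\begin{equation}\label{eq:trunc}
F(f\wedge L\lambda)\le F(f)\qquad\text{for all }L\ge1 .
\end{equation}

\section{Process level description}\label{s:proc}

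Consider a finite point process on $[0,1]\times X$, whose atoms are birth times and rods. Let $\eta_t$ be the configuration of rods born up to time $t$, and let $\mu_t=\eps\eta_t$. The indicator that a rod $z$ still fits is
\[
A_t(z)=1\{z\text{ overlaps no rod of }\eta_t\}.
\]

\begin{definition}
The point process is a \emph{birth process with rate $h$} if, in its own filtration, it has compensator $\eps^{-1}h_t(z)\,dz\,dt$, where $h$ is bounded and predictable and $h_t(z)=0$ whenever $A_{t-}(z)=0$. We write $\rho_t=\int_0^th_s\,ds$.
\end{definition}

The rods of a birth process never overlap. In the form used in \cite{IMS}, the process solves
\[
\la\theta,\mu_t\ra=\eps R^{-3}\int_0^t\int_X\int_0^\infty\theta(z)\,1\{r\le\eps^{-1}h_s(z)\}\,\mathcal N(ds,dz,dr),
\]
where $\mathcal N$ is a Poisson measure of unit intensity. We only use the compensator. For bounded deterministic $\theta$, the process $\la\theta,\mu_t-\rho_t\ra$ is a martingale, and if $h\le\Gamma$ then
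\begin{equation}\label{eq:var}
\E\la\theta,\mu_t-\rho_t\ra^2\le\Gamma\eps R^{-3}\|\theta\|_0^2 .
\end{equation}

An important special case is \emph{sequential deposition}. Rods arrive at a bounded deterministic rate $\eps^{-1}b_t(z)$ and are kept if they fit, so that $h_t=b_tA_{t-}$.

Finally, if $h$ is at most a constant multiple of $\lambda$, its \emph{cost} is
\[
J(h)=\E\int_0^1\Ent(h_t)\,dt .
\]

\section{Assumptions on the activity and the scaling}\label{s:ass}

\begin{assumption}\label{ass}
The activity is $\lambda(z)/\eps$, where $\lambda$ is measurable and $0\le\lambda\le\Lambda$ for some $\Lambda<\infty$.
\end{assumption}

No continuity or smallness is required, and $\lambda$ may depend on $\eps$ and $R$ unless we say otherwise. By \eqref{eq:steiner}, a rod placed at random among $1/\eps$ rods per unit volume overlaps a number of them that is of order one. So $1/\eps$ plays the role of the system size, while the volume fraction is of order $\eps$. This is Onsager's scaling.

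Constants $C$ may depend on $\Lambda$ and on the bound assumed for a birth rate. They never depend on $\eps$ or $R$.

\section{Main results and examples}\label{s:main}

\begin{theorem}[Main result]\label{thm:main}
Under Assumption \ref{ass},
\[
\big|p_{\eps,R}(\lambda)+\inf F\big|\le C\sqrt\eps ,
\]
where $C$ depends only on $\Lambda$. If $\lambda$ is a positive constant, then $-\inf F$ equals Onsager's pressure $P(\lambda)$ for every $R$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:equiv} with $G=0$, the number $-p_{\eps,R}(\lambda)$ is the least cost of a birth process, and it is attained by a rate $h\le\lambda$. Proposition \ref{prop:lower} shows that this cost is at least $\inf F-C\sqrt\eps$. Corollary \ref{cor:upper} shows that it is at most $F(\psi)+C\sqrt\eps$ for every $0\le\psi\le\lambda$, and such $\psi$ suffice by \eqref{eq:trunc}. The last assertion is Lemma \ref{lem:hom}.
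\end{proof}

The pressure sees only the minimum of $F$. The next theorem identifies $F$ as the free energy of every profile, stable or not.

\begin{theorem}[Large deviations]\label{thm:ldp}
Fix $R$ and $\lambda$. As $\eps\to0$, the empirical measure of the Gibbs ensemble satisfies a large deviation principle in the weak topology, with speed $R^3/\eps$ and good rate function $F-\inf F$.
\end{theorem}

For constant $\lambda>0$, let $\M_\lambda$ be the set of minimizers of $\Phi_\lambda$. Let $n_{\eps,R}(\lambda)=\E\la1,\mu\ra$ be the rescaled density. The orientations in the unit cube at $x$ are recorded by the measure
\[
\nu_x=\eps\sum_{i:\,x_i\in x+[0,1)^3}\delta_{u_i}.
\]

\begin{theorem}[Isotropic--nematic transition]\label{thm:trans}
There are $\lambda_c\in(0,\infty)$ and $0<n_-<n_+$ with the following properties.
\begin{enumerate}
\item[(a)] For $\lambda<\lambda_c$ the set $\M_\lambda$ consists of one constant function. For $\lambda>\lambda_c$ it is compact and contains no constant function. The left and right derivatives of $P$ with respect to $\log\lambda$ at $\lambda_c$ are $n_-$ and $n_+$. As $\lambda\to\infty$, the largest eigenvalue of $\int u\otimes u\,\psi\,d\sigma/\int\psi\,d\sigma$ tends to $1$, uniformly over $\psi\in\M_\lambda$.
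\item[(b)] For $0<s\le1$ and all $\eps$ and $R$,
\[
n_{\eps,R}(\lambda_ce^{-s})\le n_-+C\frac{\sqrt\eps}s,\qquad n_{\eps,R}(\lambda_ce^{s})\ge n_+-C\frac{\sqrt\eps}s .
\]
\item[(c)] For every constant $\lambda>0$,
\[
\lim_{\eps\to0}\ \sup_{R\ge4}\ \E\,d(\nu_x,\M_\lambda)=0,\qquad
\E\,d(\nu_x,\nu_{x+y})^2\le C\eps^{1/4}(1+|y|).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) concerns only $\Phi_\lambda$ and is proved in Appendix \ref{a:hom}. Part (c) is proved in Subsection \ref{ss:order}. For (b), the function $p_{\eps,R}$ is convex in $\log\lambda$, with derivative $n_{\eps,R}$. By Theorem \ref{thm:main} and the convexity of $P$ in $\log\lambda$,
\[
n_{\eps,R}(\lambda_ce^s)\ge\frac{p_{\eps,R}(\lambda_ce^s)-p_{\eps,R}(\lambda_c)}s\ge\frac{P(\lambda_ce^s)-P(\lambda_c)-C\sqrt\eps}s\ge n_+-C\frac{\sqrt\eps}s .
\]
The other bound is symmetric.
\end{proof}

\begin{remark}
Part (b) says that the density rises by an amount of order one within an activity window of width $O(\sqrt\eps)$, however large the box is. By (a) and (c), for $\lambda>\lambda_c$ the rods in a unit cube follow an anisotropic Onsager distribution with high probability. Two cubes at distance $o(\eps^{-1/4})$ follow the same one, including its preferred directions.
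\end{remark}

\begin{remark}
Let $a(n)$ be the minimum of $\Phi_1(\psi)$ subject to $\int\psi\,d\sigma=n$. This is Onsager's free energy at density $n$, and $P(\lambda)=\sup_n(n\log\lambda-a(n))$. Theorem \ref{thm:main} therefore gives his equation of state together with the Maxwell construction. Numerically, the coexisting concentrations $\pi n_\mp/4$ are about $3.29$ and $4.19$ \cite{VL}. We do not use these values.
\end{remark}

\begin{example}[Walls and fields]
Let $\Omega\subset\T$ be a container and let $U$ be an external potential that is bounded below. Set $\lambda(z)=e^{-U(z)}$ if the rod $z$ lies inside $\Omega$, and $\lambda(z)=0$ otherwise. Theorem \ref{thm:main} then justifies the nonlocal second-virial functional $F$ for confined rods, including containers whose size is comparable to the rod length.
\end{example}

\begin{example}[Random sequential adsorption]
Let rods be deposited at a constant rate $b$. By Proposition \ref{prop:mf} below, the limiting density solves $\partial_tf=be^{-\pi f/2}$. The rescaled density at time $t$ therefore converges to $\frac2\pi\log(1+\frac\pi2bt)$, with mean square error $O(\eps)$.
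\end{example}

\section{Equivalence between the measure-valued formulation and the Gibbs ensemble}\label{s:equiv}

Let $G$ be a bounded function on finite measures that is Lipschitz for $d$, with constant $\kappa\ge0$. Define $Z(G)$ by inserting the factor $\exp(-\eps^{-1}R^3G(\mu))$ in the integral that defines $Z$.

\begin{proposition}\label{prop:equiv}
Every birth process whose rate $h$ is at most a constant multiple of $\lambda$ satisfies
\begin{equation}\label{eq:rep}
-\eps R^{-3}\log Z(G)\le J(h)+\E\,G(\mu_1).
\end{equation}
Equality holds for a birth process with $h\le e^\kappa\lambda$. If $G=0$, its final configuration $\eta_1$ is the Gibbs ensemble.
\end{proposition}

\begin{proof}
Let $\mathbb Q$ be the law of the Poisson process on $[0,1]\times X$ with intensity $\eps^{-1}\lambda(z)\,dt\,dz$. For a configuration $\xi$, put
\[
D(\xi)=1\{\xi\text{ has no overlap}\}\exp\big(-\eps^{-1}R^3G(\eps\xi)\big).
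\]
Then $Z(G)=\exp(\eps^{-1}R^3\la\lambda,1\ra)\,\E_{\mathbb Q}D(\eta_1)$. By the likelihood formula for point processes \cite[Ch.~VIII]{Br}, the law $\mathbb P$ of a birth process with rate $h$ has relative entropy
\[
H(\mathbb P\,|\,\mathbb Q)=\eps^{-1}\,\E\int_0^1\!\!\int_X\Big(h\log\frac h\lambda-h+\lambda\Big)dz\,dt=\eps^{-1}R^3\big(J(h)+\la\lambda,1\ra\big).
\]
Jensen's inequality gives $-\log\E_{\mathbb Q}D\le H(\mathbb P\,|\,\mathbb Q)-\E_{\mathbb P}\log D$, which is \eqref{eq:rep}. Equality holds for $d\mathbb P^*=D(\eta_1)\,d\mathbb Q/\E_{\mathbb Q}D$. For $G=0$, the law of $\eta_1$ under $\mathbb P^*$ is the Gibbs ensemble.

It remains to find the rate of $\mathbb P^*$. Let $D_t(\xi)=\E_{\mathbb Q}D(\xi+\eta_1-\eta_t)$. This is positive when $\xi$ has no overlap. Define
\[
h_t(z)=\lambda(z)\,\frac{D_t(\eta_{t-}+\delta_z)}{D_t(\eta_{t-})}.
\]
Let $\Psi_t(z)\ge0$ be predictable. The Mecke formula \cite[Thm.~4.1]{La} and the independence of Poisson increments give
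\begin{align*}
\E_{\mathbb Q}\Big[D(\eta_1)\sum_{\text{atoms }(t,z)}\Psi_t(z)\Big]
&=\eps^{-1}\E_{\mathbb Q}\iint\Psi_t(z)\,D_t(\eta_{t-}+\delta_z)\,\lambda(z)\,dz\,dt\\
&=\eps^{-1}\E_{\mathbb Q}\Big[D(\eta_1)\iint\Psi_t(z)h_t(z)\,dz\,dt\Big].
\end{align*}
So $\eps^{-1}h$ is the intensity under $\mathbb P^*$. It vanishes if $z$ overlaps $\eta_{t-}$. Adding one rod moves the empirical measure by at most $\eps R^{-3}$ in the metric $d$. Hence $D(\xi+\delta_z)\le e^\kappa D(\xi)$, and $h\le e^\kappa\lambda$.
\end{proof}

\section{Details of the proofs}\label{s:proofs}

The geometry of the rods enters through the following lemma, which is proved in Appendix \ref{a:op}.

\begin{lemma}\label{lem:op}
The operator $K$ is compact on $H^0$, and the following bounds hold with an absolute constant $C$.
\begin{enumerate}
\item[(i)] $\|Kf\|_1\le C\|f\|_0$ and $\|Kf\|_0\le C\|f\|_{-1}$.
\item[(ii)] $\|(W-K)f\|_0\le C\eps\|f\|_0$.
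\item[(iii)] If $z'\in X$ and $|w|\le1$, then $\|w\,1\{\cdot\sim z'\}\|_{-1}^2\le C\eps^2R^{-3}$.
\end{enumerate}
\end{lemma}

\subsection{The martingale for the available volume}

For a birth process, define
\[
M_t(z)=A_t(z)\exp\big(W\rho_t(z)\big).
\]
The indicator $A_t$ oscillates on microscopic scales. The next lemma says that its local average is $\exp(-W\rho_t)$, whatever the rate is.

\begin{lemma}\label{lem:mart}
Suppose $h\le\Gamma$, and let $w$ be deterministic with $|w|\le\Gamma$. Then $0\le M_t\le C$, $\E M_t(z)=1$, and
\[
\E\|w(M_t-1)\|_{-1}^2\le C\eps,\qquad0\le t\le1,
\]
where $C$ depends only on $\Gamma$.
\end{lemma}

\begin{proof}
The bound on $M$ follows from $W\rho_t\le\Gamma W1$. When a rod $z'$ is born at time $s$, the value $M(z)$ jumps by $-M_{s-}(z)1\{z\sim z'\}$. Between births it has derivative $M_s(z)Wh_s(z)$. Therefore
\[
M_t(z)-1=-\int_0^t\!\!\int_XM_{s-}(z)\,1\{z\sim z'\}\,\tilde\eta(ds,dz'),
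\]
where $\tilde\eta$ is the compensated point process. This gives the mean. Apply the It\^o isometry in the Hilbert space $H^{-1}$, and then Lemma \ref{lem:op}(iii):
\[
\E\|w(M_t-1)\|_{-1}^2=\E\int_0^t\!\!\int_X\big\|wM_{s-}1\{\cdot\sim z'\}\big\|_{-1}^2\,\frac{h_s(z')}\eps\,dz'\,ds\le C\eps^2R^{-3}\cdot\frac{\Gamma R^3}\eps .\qedhere
\]
\end{proof}

\subsection{Identification of the limit for sequential deposition}

For a bounded deterministic $b\ge0$, consider the equation
\begin{equation}\label{eq:pide}
\partial_tf_t=b_t\,e^{-Kf_t},\qquad f_0=0 .
\end{equation}
It has a unique bounded nonnegative solution by Picard iteration, because $f\mapsto e^{-Kf}$ is bounded and Lipschitz on the nonnegative functions in $L^\infty$.

\begin{proposition}\label{prop:mf}
For sequential deposition with $b\le\Gamma$,
\[
\E\|\rho_t-f_t\|_{-1}^2\le C\eps,\qquad\E\la\theta,\mu_t-f_t\ra^2\le C\eps\|\theta\|_1^2
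\]
for all $t\le1$ and all smooth $\theta$. Moreover, for almost every $t$ we have $\E h_t=(1+\bar r_t)\,\partial_tf_t$ with $\|\bar r_t\|_0\le C\sqrt\eps$.
\end{proposition}

\begin{proof}
For almost every $t$ we have $h_t=b_tA_t=\partial_tf_t\,M_t\,e^{Kf_t-W\rho_t}$. Thus
\begin{equation}\label{eq:split}
h_t-\partial_tf_t=\partial_tf_t\,(M_t-1)+\partial_tf_t\,r_t,\qquad r_t=M_t\big(e^{Kf_t-W\rho_t}-1\big).
\end{equation}
The functions $M_t$, $Kf_t$ and $W\rho_t$ are bounded. So Lemma \ref{lem:op}(i) and (ii) give
\[
\|r_t\|_0\le C\|Kf_t-W\rho_t\|_0\le C\big(\|\rho_t-f_t\|_{-1}+\eps\big).
\]
Let $e(t)^2=\E\|\rho_t-f_t\|_{-1}^2$. Integrate \eqref{eq:split} in time, and apply Lemma \ref{lem:mart} with $w=\partial_tf_t$. This gives $e(t)\le C\sqrt\eps+C\int_0^te(s)\,ds$, and so $e(t)\le C\sqrt\eps$ by Gronwall's inequality. The bound for $\mu_t$ follows from \eqref{eq:var}. For the last claim, take expectations in \eqref{eq:split}, use $\E M_t=1$, and set $\bar r_t=\E r_t$.
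\end{proof}

\begin{corollary}\label{cor:upper}
Let $0\le\psi\le L\lambda$. There is a birth process, with rate at most $C\lambda$, such that
\[
J(h)\le F(\psi)+C\sqrt\eps,\qquad\E\la\theta,\mu_1-\psi\ra^2\le C\eps\|\theta\|_1^2
\]
for all smooth $\theta$. Here $C$ depends only on $L$ and $\Lambda$.
\end{corollary}

\begin{proof}
Use sequential deposition with $b_t=\psi e^{tK\psi}$. The solution of \eqref{eq:pide} is then $f_t=t\psi$, which gives the second bound. Where $h_t>0$ we have $\log(h_t/\lambda)=\log(\psi/\lambda)+tK\psi$. Hence
\[
J(h)=\int_0^1\Big\la(1+\bar r_t)\psi,\ \log\frac\psi\lambda-1+tK\psi\Big\ra dt .
\]
The part without $\bar r_t$ equals $F(\psi)$. The remainder is $O(\sqrt\eps)$, since $\psi\log(\psi/\lambda)$, $\psi$ and $K\psi$ are bounded.
\end{proof}

\subsection{A lower bound on the cost of any birth process}

We now show that no birth process does better than sequential deposition, to leading order.

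\begin{proposition}\label{prop:lower}
Let $L\ge1$ and consider a birth process with $h\le L\lambda$. There is a random density $g$, with $0\le g\le L\lambda$, such that
\[
\E\Big[F(g)+\frac1{2\sqrt\eps}\|g-\rho_1\|_{-1}^2\Big]\le J(h)+C\sqrt\eps .
\]
Here $C$ depends only on $L$ and $\Lambda$.
\end{proposition}

\begin{proof}
Write $\rho=\rho_1$ and $\alpha=\eps^{-1/2}$. Steps 1 and 2 are carried out for each realization separately.

\emph{Step 1: smoothing the profile.} Let $\varphi\in H^1$ be the minimizer of
\[
\frac1{2\alpha}\|\varphi\|_1^2+\la\lambda,e^{-\varphi}\ra+\la\rho,\varphi\ra .
\]
This functional is strongly convex and lower semicontinuous. So $\varphi$ exists, is unique, and depends continuously on $\rho$. In particular it is measurable.

Since $\rho\le L\lambda$, the function $a\mapsto\lambda e^{-a}+\rho a$ is nonincreasing for $a\le-\log L$. Replacing $\varphi$ by $\max(\varphi,-\log L)$ does not increase $\|\varphi\|_1$ either. By uniqueness, $\varphi\ge-\log L$.

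Put $g=\lambda e^{-\varphi}$, so that $0\le g\le L\lambda$, and put $y=\|g-\rho\|_{-1}$. The Euler--Lagrange equation is $(1-\Delta_x)\varphi=\alpha(g-\rho)$. It implies
\begin{equation}\label{eq:EL}
\|\varphi\|_1=\alpha y,\qquad\la g-\rho,\varphi\ra=\alpha y^2,\qquad\|e^{-\varphi}\|_1\le L(1+\alpha y).
\end{equation}

\emph{Step 2: convex duality.} For $a\ge0$ and $v\in\R$ we have $a(\log(a/\lambda)-1)\ge av-\lambda e^v$. Apply this with $a=h_t(z)$ and $v=W\rho_t(z)-\varphi(z)$, at the points where $A_{t-}(z)=1$ and $\lambda(z)>0$. We obtain
\[
h_t\Big(\log\frac{h_t}\lambda-1\Big)\ge h_t\,(W\rho_t-\varphi)-gM_{t-}.
\]
At all other points both sides vanish, so the inequality holds everywhere. The symmetry of $W$ gives $\int_0^1\la h_t,W\rho_t\ra\,dt=\frac12\la\rho,W\rho\ra$. Integrating over $t$ and $z$, we find
\begin{equation}\label{eq:dual}
\int_0^1\Ent(h_t)\,dt\ge\frac12\la\rho,W\rho\ra-\la\rho,\varphi\ra-\la g,1\ra-\int_0^1\la e^{-\varphi},\lambda(M_t-1)\ra\,dt .
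\end{equation}

We estimate the right side term by term. By Lemma \ref{lem:op}(i) and (ii),
\[
\la\rho,W\rho\ra\ge\la\rho,K\rho\ra-C\eps=\la g,Kg\ra+\la\rho-g,K(\rho+g)\ra-C\eps\ge\la g,Kg\ra-Cy-C\eps .
\]
Since $\Ent(g)=-\la g,\varphi+1\ra$, the identities \eqref{eq:EL} give
\[
-\la\rho,\varphi\ra-\la g,1\ra=\Ent(g)+\alpha y^2 .
\]
The last integral in \eqref{eq:dual} is at most $L(1+\alpha y)m$, where $m=\int_0^1\|\lambda(M_t-1)\|_{-1}\,dt$. Combining these bounds and using Young's inequality,
\begin{align*}
\int_0^1\Ent(h_t)\,dt&\ge F(g)+\alpha y^2-Cy-C\eps-L(1+\alpha y)m\\
&\ge F(g)+\frac\alpha2y^2-C\big(\eps+\alpha^{-1}+m+\alpha m^2\big).
\end{align*}

\emph{Step 3: taking expectations.} Lemma \ref{lem:mart} with $w=\lambda$ gives $\E m^2\le C\eps$. With $\alpha=\eps^{-1/2}$, each error term has expectation at most $C\sqrt\eps$.
\end{proof}

Note that $\varphi$ depends on the whole trajectory. This causes no difficulty, because the martingale is estimated in norm and is never integrated against $\varphi$ in the It\^o sense.

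\subsection{Proof of Theorem \ref{thm:ldp}}

We first check that $F$ has compact level sets. The functional $\Ent$ is lower semicontinuous. Its level sets are uniformly integrable and compact, and $F\ge\Ent$. So it suffices to show that $\la f,Kf\ra$ is lower semicontinuous on these level sets.

Let $f_n\to f$ weakly with $\Ent(f_n)$ bounded. Along a subsequence, $f_n\wedge l$ converges weakly in $H^0$ to some $f^l$, for every integer $l$. By uniform integrability, $f^l$ increases to $f$. As $K$ is compact and preserves nonnegativity,
\[
\liminf_n\la f_n,Kf_n\ra\ge\lim_n\la f_n\wedge l,K(f_n\wedge l)\ra=\la f^l,Kf^l\ra .
\]
The right side increases to $\la f,Kf\ra$, as required.

A Laplace principle for bounded Lipschitz functions, with a good rate function, implies the large deviation principle \cite[Thm.~1.2.3 and Cor.~1.2.5]{DE}. In the Gibbs ensemble, $\E\exp(-\eps^{-1}R^3G(\mu))=Z(G)/Z(0)$. It is therefore enough to prove, for every bounded Lipschitz $G$, that
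\begin{equation}\label{eq:laplace}
\lim_{\eps\to0}\big(-\eps R^{-3}\log Z(G)\big)=\inf(F+G).
\end{equation}

Let $0\le\psi\le L\lambda$. The process of Corollary \ref{cor:upper} has $\E\,d(\mu_1,\psi)\to0$. By \eqref{eq:rep}, the upper limit in \eqref{eq:laplace} is at most $F(\psi)+G(\psi)$. This extends to every $\psi$ with $F(\psi)<\infty$, by \eqref{eq:trunc} and the convergence $\psi\wedge L\lambda\to\psi$ in $L^1$.

For the lower limit, apply Proposition \ref{prop:lower} to the optimal process of Proposition \ref{prop:equiv}, with $L=e^\kappa$. The cost $J(h)$ is bounded and $F$ is bounded below, so $\E\|g-\rho_1\|_{-1}^2\le C\sqrt\eps$. Together with \eqref{eq:var}, this gives $\E\,d(\mu_1,g)\to0$. Hence
\[
-\eps R^{-3}\log Z(G)=J(h)+\E\,G(\mu_1)\ge\E\big[F(g)+G(g)\big]-o(1)\ge\inf(F+G)-o(1).\qed
\]

\subsection{Homogeneous states and orientational order}\label{ss:order}

In this subsection $\lambda>0$ is constant. We first show that spatial modulation cannot lower the free energy.

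\begin{lemma}\label{lem:hom}
If $0\le g\le\lambda$, then
\begin{equation}\label{eq:hom}
F(g)\ge R^{-3}\int_\T\Phi_\lambda\big(Sg(x,\cdot)\big)\,dx+\frac1{2\lambda}\big(\|g\|_0^2-\|Sg\|_0^2\big).
\end{equation}
Consequently $\inf F=-P(\lambda)$.
\end{lemma}

\begin{proof}
Since $\la g,Kg\ra=\la Sg,K_0Sg\ra$, the first term on the right of \eqref{eq:hom} equals $F(g)-\Ent(g)+\Ent(Sg)$. The function $a\mapsto a(\log(a/\lambda)-1)-a^2/(2\lambda)$ is convex on $[0,\lambda]$, and $S$ is an average of measure-preserving maps. Jensen's inequality now gives \eqref{eq:hom}.

The last term of \eqref{eq:hom} is nonnegative, so $\inf F\ge-P(\lambda)$ by \eqref{eq:trunc}. Equality holds because $F(\psi)=\Phi_\lambda(\psi)$ when $\psi$ does not depend on $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trans}(c)]
Realize the Gibbs ensemble by the optimal birth process for $G=0$, and take $g$ from Proposition \ref{prop:lower} with $L=1$. Theorem \ref{thm:main} gives $J(h)\le\inf F+C\sqrt\eps$. Put $\beta=\eps^{1/4}$. Using Lemma \ref{lem:hom}, we obtain three bounds:
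\begin{gather}
\E\|g-\rho_1\|_{-1}^2\le C\eps,\qquad\E\big(\|g\|_0^2-\|Sg\|_0^2\big)\le C\beta^2,\label{eq:b1}\\
\E\,R^{-3}\int_\T\big[\Phi_\lambda(Sg(x,\cdot))+P(\lambda)\big]dx\le C\beta^2 .\label{eq:b2}
\end{gather}

Fix a function $\theta$ on $\Sp$ with $|\theta|\le1$. For a function $f$ on $X$, write $f^\theta(x)=\int\theta(u)f(x,u)\,\sigma(du)$. Let $\chi f^\theta(x)$ be the integral of $f^\theta$ over $x+[0,1)^3$, and write $\nu^\theta(x)=\int\theta\,d\nu_x$.

\emph{Step 1: comparison with $g$.} By \eqref{eq:var}, $\E|\nu^\theta(x)-\chi\rho_1^\theta(x)|^2\le\lambda\eps$. The Fourier multiplier of $\chi$ is $O((1+|k|)^{-1})$. So the first bound in \eqref{eq:b1} gives
\begin{equation}\label{eq:nu}
\E\|\nu^\theta-\chi g^\theta\|_0^2\le C\eps .
\end{equation}

\emph{Step 2: slow variation.} The operator $S$ has multiplier $j(k\cdot u)$, where $j(r)=\sin(r/2)/(r/2)$. Put $w_k(u)=1-j(k\cdot u)^2$, so that $w_k(u)\ge c\min(1,|k\cdot u|^2)$ for some $c>0$. By \eqref{eq:b1} and $g\le\lambda$,
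\[
\E\sum_k\int(w_k+\beta^2)|g_k|^2d\sigma\le C\beta^2 .
\]
For $k\ne0$, the variable $k\cdot u$ is uniform on $[-|k|,|k|]$ under $\sigma$. Hence $\int(w_k+\beta^2)^{-1}d\sigma\le C(1+(\beta|k|)^{-1})$, and the Cauchy--Schwarz inequality gives
\[
\Big|\int\theta g_k\,d\sigma\Big|^2\le C\Big(1+\frac1{\beta|k|}\Big)\int(w_k+\beta^2)|g_k|^2d\sigma .
\]
Multiply by $|e^{ik\cdot y}-1|^2\le\min(4,2|k||y|)$ and sum over $k$. The result is
\begin{equation}\label{eq:slow}
\E\|g^\theta(\cdot+y)-g^\theta\|_0^2\le C(\beta^2+\beta|y|).
\end{equation}
The Gibbs ensemble is translation invariant. So \eqref{eq:nu} and \eqref{eq:slow} yield $\E|\nu^\theta(x+y)-\nu^\theta(x)|^2\le C\beta(1+|y|)$ for every $x$. Summing over the test functions that define $d$ proves the second claim of (c).

\emph{Step 3: closeness to a minimizer.} Averaging \eqref{eq:slow} over the unit cube gives $\E\|\chi g^\theta-g^\theta\|_0^2\le C\beta$. Since $j\ge-1/3$, we have $(1-j)^2\le2(1-j^2)$, and so $\E\|g-Sg\|_0^2\le C\beta^2$ by \eqref{eq:b1}. With \eqref{eq:nu}, these bounds give
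\[
\E\,R^{-3}\int_\T d\big(\nu_x,Sg(x,\cdot)\big)\,dx\le C\sqrt\beta .
\]
The set $\{0\le\psi\le\lambda\}$ is weakly compact, and $\Phi_\lambda$ is lower semicontinuous on it. So for each $\delta>0$ there is $C_\delta$ such that
\[
d(\psi,\M_\lambda)\le\delta+C_\delta\big[\Phi_\lambda(\psi)+P(\lambda)\big]
\]
on this set. Apply this to $\psi=Sg(x,\cdot)$, and use \eqref{eq:b2} and translation invariance. We get
\[
\E\,d(\nu_x,\M_\lambda)\le C\sqrt\beta+\delta+CC_\delta\beta^2
\]
for all $R$. Let $\eps\to0$ and then $\delta\to0$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:op}}\label{a:op}

Both $K$ and $W$ commute with translations. On the Fourier mode $k$ they act as integral operators on $L^2(\sigma)$, with kernels
\[
K_k(u,u')=2|u\times u'|\,j(k\cdot u)\,j(k\cdot u'),\qquad W_k(u,u')=\eps^{-1}\int_{E_{u,u'}}e^{-ik\cdot y}\,dy,
\]
where $j(r)=\sin(r/2)/(r/2)$.

(i) The variable $k\cdot u$ is uniform on $[-|k|,|k|]$, and $\int_\R j^2=2\pi$. So $\int j(k\cdot u)^2d\sigma\le\min(1,\pi/|k|)$. The Hilbert--Schmidt norm of $K_k$ therefore satisfies
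\begin{equation}\label{eq:HS}
\|K_k\|_{\mathrm{HS}}\le2\min(1,\pi/|k|).
\end{equation}
This proves (i). It also shows that $K$ is compact, being a direct sum of compact operators whose norms tend to zero.

(ii) Suppose $u\times u'\ne0$, and let $e$ be a unit vector normal to $u$ and $u'$. The set $E_{u,u'}$ contains the prism
\[
\{su+s'u'+re:|s|,|s'|\le1/2,\ |r|<\eps\}.
\]
By \eqref{eq:steiner}, the rest of $E_{u,u'}$ has volume at most $C\eps^2$. The prism contributes exactly $K_k(u,u')\,j(2\eps k\cdot e)$ to $W_k(u,u')$. Since $|1-j(r)|\le|r|$,
\[
|W_k(u,u')-K_k(u,u')|\le C\eps+2\eps|k|\,|K_k(u,u')| .
\]
By \eqref{eq:HS}, $\|W_k-K_k\|_{\mathrm{HS}}\le C\eps$ uniformly in $k$.

(iii) Let $z'=(x',u')$ and $\varphi\in H^1$, and fix $u$. Choose a smooth cutoff $\zeta$ that equals $1$ on the ball of radius $3/2$ about $x'$ and is supported in the open ball of radius $2$. The latter ball embeds in $\T$.

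Every $v\in H^1(\R)$ satisfies $\sup v^2\le\int(v^2+v'^2)$. Apply this to $\zeta\varphi(\cdot,u)$ along the normal direction of any plane. It shows that the $L^2$ norm of $\zeta\varphi(\cdot,u)$ on the plane is at most $C\|\varphi(\cdot,u)\|_{H^1(\T)}$, where this last norm is not normalized by the volume. The set $x'+E_{u,u'}$ lies in a slab of thickness $2\eps$, and its sections have bounded area. Hence
\[
\int_{x'+E_{u,u'}}|\varphi(x,u)|\,dx\le C\eps\|\varphi(\cdot,u)\|_{H^1(\T)} .
\]
Integrating over $u$ gives $|\la w1\{\cdot\sim z'\},\varphi\ra|\le C\eps R^{-3/2}\|\varphi\|_1$. This is (iii) by duality.\qed

\section{Proof of Theorem \ref{thm:trans}(a)}\label{a:hom}

The bifurcation used below is known \cite{KR,Vo}. We include a proof of the global statements that we need. Put $B(\psi)=\iint|u\times u'|\psi(u)\psi(u')\,\sigma(du)\sigma(du')$, and regard $K_0$ as an operator on functions on $\Sp$.

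\emph{Step 1: minimizers.} Truncating $\psi$ at $\lambda$ lowers $\Phi_\lambda$, so minimizers exist by weak compactness. They are positive, because the entropy has infinite slope at zero, and they satisfy
\begin{equation}\label{eq:sc}
\psi=\lambda e^{-K_0\psi}.
\end{equation}
They are therefore even, and they are bounded and Lipschitz locally uniformly in $\lambda$. In particular $\M_\lambda$ is compact. Substituting \eqref{eq:sc} in $\Phi_\lambda$ gives
\[
P(\lambda)=n+B(\psi),\qquad n=\int\psi\,d\sigma .
\]
The best constant function is $n_0=n_0(\lambda)$, defined by $n_0e^{\pi n_0/2}=\lambda$. It gives the value $P_0(\lambda)=n_0+\frac\pi4n_0^2\le P(\lambda)$. As functions of $\log\lambda$, $P_0$ has derivative $n_0$, while $P$ is convex and has $n$ as a subgradient.

\emph{Step 2: anisotropic minimizers are denser.} We have $|u\times u'|=1-\sum_{i\ge1}c_i(u\cdot u')^{2i}$ with $c_i>0$ and $\sum c_i=1$. Thus
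\[
B(\psi)=\frac\pi4n^2+B(\psi-n)=\frac\pi4n^2-\sum_{i\ge1}c_i\Big|\int u^{\otimes2i}(\psi-n)\,d\sigma\Big|^2 .
\]
For an even continuous $\psi$, the sum vanishes only if $\psi$ is constant, by the Stone--Weierstrass theorem. So every minimizer has $n+\frac\pi4n^2\ge P\ge P_0$. This means $n\ge n_0$, and the inequality is strict if $\psi$ is not constant.

It follows that $P-P_0$ is nondecreasing in $\lambda$. It has a positive right derivative at every $\lambda$ where a nonconstant minimizer exists. For $\lambda<2/\pi$, the right side of \eqref{eq:sc} is a contraction on nonnegative functions in the supremum norm, so $P=P_0$ there. Define $\lambda_c=\sup\{\lambda:P(\lambda)=P_0(\lambda)\}>0$. Then $\M_\lambda=\{n_0\}$ for $\lambda<\lambda_c$, and $\M_\lambda$ contains no constant for $\lambda>\lambda_c$.

\emph{Step 3: the transition precedes the linear instability.} On spherical harmonics of degree $l$, the operator $K_0$ acts as multiplication by a number $\omega_l$. Direct integration gives $\omega_0=\pi/2$ and $\omega_2=-\pi/16$. Its Hilbert--Schmidt norm gives $\sum_l(2l+1)\omega_l^2=8/3$. Since
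\[
\frac83-\frac{\pi^2}4-\frac{5\pi^2}{256}<\Big(\frac\pi{16}\Big)^2,
\]
the lowest eigenvalue is $-\pi/16$. As $K_0$ is compact on $C(\Sp)$, the operator $I+n_0K_0$ is invertible there whenever $n_0<16/\pi$.

Let $\lambda_*$ be the activity with $n_0(\lambda_*)=n_*:=16/\pi$. Let $Y(u)=(3u_3^2-1)/2$, for which $\int Y^2d\sigma=1/5$ and $\int Y^3d\sigma=2/35$. Then
\[
\Phi_{\lambda_*}\big(n_*(1+sY)\big)-\Phi_{\lambda_*}(n_*)=n_*\Big(\frac{s^2}{10}-\frac{s^3}{105}+O(s^4)\Big)-n_*^2\,\frac{\pi s^2}{160}=-\frac{n_*s^3}{105}+O(s^4).
\]
This is negative for small $s>0$. Hence $P(\lambda_*)>P_0(\lambda_*)$, and so $\lambda_c<\lambda_*$.

\emph{Step 4: the jump.} Choose minimizers $\psi_\lambda$ with $\lambda\downarrow\lambda_c$. A subsequence converges uniformly to some $\psi_c\in\M_{\lambda_c}$. By Step 3 and the implicit function theorem, the constants $n_0(\lambda)$ are the only solutions of \eqref{eq:sc} near $n_0(\lambda_c)$ when $\lambda$ is near $\lambda_c$. The $\psi_\lambda$ are not constant, so $\psi_c$ is not constant. The left derivative of $P$ in $\log\lambda$ at $\lambda_c$ is $n_-=n_0(\lambda_c)$. By Step 2, the right derivative satisfies $n_+\ge\int\psi_c\,d\sigma>n_-$.

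\emph{Step 5: alignment at high activity.} Let $\psi=n\phi$ be a minimizer, with $\int\phi\,d\sigma=1$. Then $n\ge n_0(\lambda)$, which tends to infinity with $\lambda$. The density $\phi$ minimizes $\int\phi\log\phi\,d\sigma+nB(\phi)$ among probability densities. Comparison with the uniform density on a cap of angular radius $1/n$ gives $B(\phi)\le C(\log n)/n$ for $n\ge2$. The matrix $Q=\int u\otimes u\,\phi\,d\sigma$ is positive semidefinite with trace one. Its largest eigenvalue is therefore at least
\[
\operatorname{tr}Q^2=1-\iint|u\times u'|^2\phi(u)\phi(u')\,\sigma(du)\sigma(du')\ge1-B(\phi),
\]
which tends to $1$.\qed

\end{document}
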